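\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cM}{\mathcal M}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\gh}{\mathfrak g}
\newcommand{\meq}{m_{\rm eq}}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Exact dynamic exponent of the Ising model\\ on negatively curved lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine rigorously the critical relaxation of the Ising model on every regular tiling of the hyperbolic plane, and on a wider class of hyperbolic lattices. Starting from the ordered state, the magnetization follows the solution of the Landau equation up to constant changes of scale. It decays as $t^{-1/2}$ at $T_c$, and its relaxation time above $T_c$ is of order $(T-T_c)^{-1}$. For the sign of the sum of $N$ interior spins, the observable of the short-time relaxation method, the bulk exponents are $\bar z=1$ and $\mu=1$. These replace the values $\bar z=1/2$ and $\mu=2$ inferred from simulations, and confirm their product. We also obtain the whole dependence on the boundary: in a lattice of $L_{\rm out}$ layers at the bulk $T_c$, the sign relaxes in a time of order $\min(N,L_{\rm out})$.
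\end{abstract}

\section{Introduction}

Negative curvature changes the way in which a spin system becomes critical. The number of sites within a given distance grows exponentially, so that one expects mean-field behavior even on a surface. For the static properties of the Ising model, this expectation is supported by series expansions, transfer matrix calculations and simulations \cite{Rietman,Krcmar,BPR}. The same growth keeps a finite fraction of the spins on the boundary, whose effect on the measured exponents is still under numerical study \cite{Dey}.

The dynamic problem was raised by Shima and Sakaniwa \cite{SS}. They started the heptagonal lattice from the ordered state, measured the average sign $Q$ of the sum of $N$ interior spins, and fitted it to
\begin{equation}
Q=\mathcal Q\bigl(tN^{-\bar z},\,\epsilon N^{1/\mu}\bigr),
\label{ansatz}
\end{equation}
where $\epsilon$ is the distance from criticality. Their estimate $\bar z=0.90(2)$ decreased when $\delta L\le3$ outer layers were left out of the sum. From this trend and a dimensional argument, they inferred $\bar z=1/2$ and $\mu=2$ for the bulk limit $\delta L\to\infty$.

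The rigorous results known to us do not decide the question. The relaxation time of a hyperbolic ball is at most polynomial in its volume \cite{BKMP}. It is bounded at very low temperature for plus boundary conditions and large coordination number \cite{Bianchi}. On regular trees it stays bounded at $T_c$ \cite{BKMP,MSW}, and the critical magnetization induced by a boundary at distance $R$ is of order $R^{-1/2}$ \cite{HK}. Static mean-field exponents have been proved for highly nonamenable graphs \cite{Schonmann}, and continuity of the transition for all nonamenable unimodular transitive graphs \cite{HutIsing}. For independent percolation, the critical two-point function is a bounded operator on $\ell^2$. This was proved by Hutchcroft for hyperbolic graphs \cite{HutHyp}, and a recent preprint treats all nonamenable quasi-transitive graphs \cite{OpenAI}.

In this paper we obtain the dynamic exponents exactly, with no restriction on the tiling. We first show that the magnetization relaxes according to mean-field theory (Theorem~\ref{thm:m}). We then prove that the scaling variables in (\ref{ansatz}) are $t/N$ and $\epsilon N$ in the bulk limit, and we find the order of the relaxation time for every $\delta L$ (Theorems~\ref{thm:Q} and \ref{thm:tau}). The mechanism is that a finite hyperbolic lattice equilibrates rapidly even at $T_c$. Consequently, waiting for a time $t$ has the same effect as placing an ordered boundary at a distance of order $t$. The static estimates needed for this argument are also proved here.

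\section{Hyperbolic Ising lattices}
\label{sec:lattice}

Our main examples are the tilings $\{p,q\}$ of the Poincar\'e disk by regular $p$-gons, $q$ of which meet at each site, with $(p-2)(q-2)>4$. The lattice of Ref.~\cite{SS} is $\{7,3\}$. The proofs apply to any connected graph of finite coordination number $q$ on whose set of sites $V$ a nonelementary Gromov hyperbolic group $\Gamma$ of automorphisms acts transitively, with finite stabilizers. This class also contains the regular trees and the compact regular honeycombs of hyperbolic space, such as $\{5,3,5\}$.

Let $d$ be the graph distance. Fix a site $o$ and put $|x|=d(o,x)$. We write $B_n(x)$ and $S_n(x)$ for the ball and the sphere of radius $n$ about $x$, and omit $x$ when $x=o$. Balls grow exponentially, and $|B_n|\le q^{n+1}$. The letters $c,C$ denote positive constants that depend only on the lattice and may change from one occurrence to the next. The notation $f\asymp g$ means $cg\le f\le Cg$.

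Put $(x|y)=\frac12[\,|x|+|y|-d(x,y)\,]$. We use three standard geometric facts \cite{GH,BH}. For a tiling, the boundary $\partial V$ below is the unit circle.
\begin{itemize}
\item[(G1)] There is $\delta_0$ such that $(x|z)\ge\min\{(x|y),(y|z)\}-\delta_0$. For some $a>0$ there is a metric with $\rho(x,y)\asymp e^{-a(x|y)}$ for $x\ne y$. The completion $\bar V=V\cup\partial V$ is compact, and $\Gamma$ acts on it by homeomorphisms.
\item[(G2)] The set $\partial V$ is infinite, and every orbit of $\Gamma$ in $\partial V$ is dense in it.
\item[(G3)] The stabilizer $\Gamma_\xi$ of a point $\xi\in\partial V$ is finite or virtually cyclic. It acts properly discontinuously on $\bar V$ with at most two boundary points removed.
\end{itemize}

For a tiling, let $\Lambda_L$ be the set of sites in the first $L$ layers of polygons. The first layer is one polygon containing $o$, and each further layer consists of the new polygons that touch the preceding one. Then
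\begin{equation}
B_{L-1}\subset\Lambda_L\subset B_{pL},\qquad \log|\Lambda_L|\asymp L .
\label{layers}
\end{equation}

The Hamiltonian is $H=-\sum_{xy}s_xs_y$, with $s_x=\pm1$ and the sum taken over bonds. Put $\beta=1/T$. Let $G_\Lambda(x,y)=\av{s_xs_y}_\Lambda$ be the zero-field correlation in a finite set $\Lambda$ with free boundary, set to zero if $x$ or $y$ is outside $\Lambda$. Its increasing limit as $\Lambda\uparrow V$ is $G$, and $\|G\|$ is the operator norm on $\ell^2(V)$. We also put
\[
\chi=\sum_xG(o,x),\qquad a_n=\sum_{x\in S_n}G(o,x),\qquad u_R=\av{s_o}^+_{B_R},
\]
where the superscript means that all spins outside $B_R$ are fixed to $+1$. The sequence $u_R$ decreases to the spontaneous magnetization $u_\infty$. The bulk critical point $\beta_c=1/T_c\in(0,\infty)$ is the threshold for $u_\infty>0$. We use the signed variable
\[
\epsilon=\beta_c-\beta,\qquad \epsilon_-=\max(-\epsilon,0).
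\]
The constant $\epsilon_0\in(0,\beta_c/2)$ depends only on the lattice and will be decreased finitely many times.

\section{Method: relaxation from the ordered state}

\subsection{Dynamics and observables}

Let $\Lambda\subset V$ be finite or infinite, with free boundary. All spins are $+1$ at $t=0$. Each spin flips in continuous time at the rate $w(2\beta s_x\sum_{y\sim x}s_y)$, where $w(v)=1/(1+e^v)$ (heat bath) or $w(v)=\min(1,e^{-v})$ (Metropolis). One unit of time thus corresponds to one sweep. For a set $W\subset\Lambda$ of $N$ sites, define
\begin{equation}
M=\sum_{x\in W}s_x,\qquad Q(t)=\E\,\sgn M(t),\qquad \tau=\inf\{t:Q(t)\le\tfrac12\},
\end{equation}
with $\sgn0=0$. For $\Lambda=V$ we also write $m(t)=\E\,s_o(t)$.

We shall compare these quantities with
\begin{equation}
\cM(t,\epsilon)=\Bigl(\frac{\epsilon}{e^{2\epsilon t}-1}\Bigr)^{1/2},\qquad \cM(t,0)=(2t)^{-1/2}.
\end{equation}
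This is the solution of the Landau equation $\dot\cM=-\epsilon\cM-\cM^3$ that is infinite at $t=0$. It decreases in $t$ and satisfies
\begin{equation}
e^{-\epsilon t}\le\sqrt{2t}\,\cM\le e^{-\epsilon t/2}\quad(\epsilon\ge0),\qquad
\cM^2\asymp t^{-1}+|\epsilon|\quad(\epsilon\le0).
\label{landau}
\end{equation}

\subsection{Known inequalities}

Consider a finite graph with weight $\exp(\sum J_{xy}s_xs_y+\sum h_xs_x)$ and $J\ge0$. In this list $G$ is its zero-field correlation, $m_x=\av{s_x}$, and a semicolon denotes a covariance.
\begin{itemize}
\item \emph{Griffiths and FKG} \cite{FV}. For $h\ge0$, averages of products of spins increase with $J$ and $h$. Also $G(x,z)\ge G(x,y)G(y,z)$. The Gibbs measure increases stochastically with $h$.
\item \emph{GHS} \cite{GHS}. For $h\ge0$, the nonnegative quantity $\av{s_x;s_y}$ decreases with each $h_z$. Equivalently,
\begin{equation}
\av{s_z;s_xs_y}\le\av{s_z;s_x}m_y+\av{s_z;s_y}m_x .
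\label{ghs}
\end{equation}
In particular $\av{s_x;s_y}\le G(x,y)$ and $m_x\le(Gh)(x)$.
\item \emph{Lebowitz} \cite{Leb}. For $h=0$, $\av{s_xs_y;s_us_v}\le G(x,u)G(y,v)+G(x,v)G(y,u)$.
\item \emph{Simon--Lieb} \cite{SL}. If a set $S$ separates $x$ from $z$, then $G(x,z)\le\sum_{y\in S}G'(x,y)G(y,z)$. Here $G'$ refers to the subgraph formed by $S$ and the sites on the side of $x$.
\item \emph{Ding--Song--Sun} \cite[Theorem 1.1]{DSS}. For every real field $f$ and every field $k\ge0$,
\begin{equation}
\av{s_o}_{f+k}-\av{s_o}_{f-k}\le2\av{s_o}_k .
\label{dss}
\end{equation}
\item \emph{Bauerschmidt--Dagallier} \cite[Theorem 1.1 and the remark closing Sec.~1.1]{BD}. Suppose that $J\equiv\beta$, that degrees are at most $q$, and that $\|G\|\le\kappa$. For every field, the Gibbs measure satisfies the logarithmic Sobolev inequality
\begin{equation}
{\rm Ent}(F^2)\le\bigl(\tfrac12+3q\beta e^{6q\beta\kappa}\bigr)\sum_x\av{[F(s)-F(s^x)]^2},
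\label{lsi}
\end{equation}
where $s^x$ is $s$ flipped at $x$. (We take their coupling matrix to be $(2q-{\rm Adj})/(3q)$, where ${\rm Adj}$ is the adjacency matrix.)
\end{itemize}
On an infinite transitive graph, $\chi<\infty$ for $\beta<\beta_c$, $\chi=\infty$ at $\beta_c$, and $u_\infty^2\ge1-\beta_c^2/\beta^2$ for $\beta>\beta_c$ \cite{DCT}. The Lebowitz inequality gives $d\chi/d\beta\le q\chi^2$, and hence
\begin{equation}
\chi\ge1/(q\epsilon)\qquad(\epsilon>0).
\label{chilow}
\end{equation}

\subsection{Conversion of time into distance}

Section~\ref{sec:static} proves, without using the dynamics, that for $|\epsilon|\le\epsilon_0$ and $R\ge1$,
\begin{gather}
\|G\|\le\kappa, \label{S1}\\
c\,\cM(CR,\epsilon)\le u_R\le C\,\cM(cR,\epsilon), \label{S2}
\end{gather}
where $\kappa<\infty$ depends only on the lattice. We take these two statements for granted until then.

All evolutions can be run with the same clocks. Give each site a ``plus'' and a ``minus'' Poisson clock of rate one, and attach a uniform random number to each ring. At a ring, the spin is set to the sign of the clock if that number is below the rate of flipping to this sign. Since $w$ is nonincreasing, this coupling preserves the order between configurations.

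Suppose that two evolutions agree initially in $B_r(x)$ and follow the same rule in $B_{r-1}(x)$. If they disagree at $x$ by time $t$, tracing back the first disagreements gives a self-avoiding path of $r$ sites that ring in succession. The probability of this event is at most
\begin{equation}
\zeta_r(t)=(2qt)^r/r!\,,\qquad\text{and}\quad \zeta_r(t)\le e^{-r}\ \text{ for }r\ge2e^2qt .
\label{speed}
\end{equation}
In particular, the evolution on $V$ is the limit of the evolutions on finite lattices.

The next lemma compares the evolution with an equilibrium state in a finite region. This is a familiar device. A logarithmic Sobolev inequality and a bound on $u_R$ were combined in Ref.~\cite{Hu} to obtain a power-law upper bound on critical relaxation in $\mathbb Z^d$.

\begin{lemma}\label{lem:compare}
There is $\lambda>0$ such that the following holds for $|\epsilon|\le\epsilon_0$. Let $F$ be an increasing function of the spins in $W$, with $|F|\le1$.

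(a) Let $W\subset U\subset\Lambda$ with $U$ finite. Let $\pi_U$ be the Gibbs measure in $U$ with the spins of $\Lambda\setminus U$ fixed to $+1$. Then
\[
\E F(s(t))\le\pi_U(F)+C|U|^{1/2}e^{-\lambda t}.
\]

(b) If $W\subset B_L$ and $B_{L+r}\subset\Lambda$, then
\[
\E F(s(t))\ge\av F^+_{B_{L+r}}-2N\zeta_r(t).
\]
\end{lemma}

\begin{proof}
(a) Freezing the spins of $\Lambda\setminus U$ at $+1$ raises the configuration. The frozen spins act as a field, and $\|G_U\|\le\kappa$ by (\ref{S1}). Hence $\pi_U$ satisfies (\ref{lsi}). The flip rates are bounded below, so the entropy relative to $\pi_U$ decays at a rate $2\lambda>0$ independent of $U$. Its initial value is $-\log\pi_U(s\equiv1)\le C|U|$. Pinsker's inequality gives the claim.

(b) The evolution in $B_{L+r}$ with plus boundary, started from all plus, dominates its own stationary version. By (\ref{speed}), it agrees with $s(t)$ on $W$ except with probability $N\zeta_r(t)$.
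\end{proof}

\section{Results: dynamic exponents}

\subsection{Magnetization of the infinite lattice}

\begin{theorem}\label{thm:m}
On every lattice of Sec.~\ref{sec:lattice}, for $|\epsilon|\le\epsilon_0$ and $t\ge1$,
\[
c\,\cM(Ct,\epsilon)\le m(t)\le C\,\cM(ct,\epsilon).
\]
In particular, $m(t)\asymp t^{-1/2}$ at $T_c$. For $\epsilon>0$, the upper and lower limits of $-t^{-1}\log m(t)$ as $t\to\infty$ are both of order $\epsilon$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:compare}(a) with $F=s_o$, $U=B_R$ and $R=\lfloor\lambda t/\log q\rfloor$. This gives $m(t)\le u_R+Ce^{-\lambda t/2}$. By (\ref{S2}) and (\ref{landau}), both terms are at most $C\cM(ct,\epsilon)$.

If $\epsilon_0$ is small, (\ref{S2}) gives a constant $R_0$ such that $u_R\ge4e^{-R}$ for $R\ge R_0$. Take $R=\max(R_0,\lceil2e^2qt\rceil)$. Lemma~\ref{lem:compare}(b) then gives $m(t)\ge u_R-2e^{-R}\ge u_R/2$, and (\ref{S2}) applies again.
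\end{proof}

\subsection{The sign of $N$ interior spins}

\begin{theorem}\label{thm:Q}
Let $|\epsilon|\le\epsilon_0$ and $t>0$, and let $W\subset\Lambda\cap B_L$ have $N$ sites, where $L\ge1$. Then
\begin{gather}
Q(t)\le C\sqrt N\,\cM(ct,\epsilon),\label{Qup}\\
Q(t)\ge1-\frac{C}{N\,\cM(C(t+L),\epsilon)^2}\qquad\text{if }\Lambda\supset B_{C(t+L)},\label{Qlow}\\
1-Ce^{Ct}/N\le Q(t)\le C|\Lambda|^{1/2}e^{-\lambda t}.\label{Qfin}
\end{gather}
\end{theorem}

\begin{proof}
\emph{Proof of (\ref{Qup}).} We first show that
\begin{equation}
\pi_U(\sgn M)\le C\,\pi_U(M)/\sqrt N .
\label{anti}
\end{equation}
Use the Fortuin--Kasteleyn (FK) representation \cite{Grimmett}. Let $Y$ be the number of sites of $W$ connected to the frozen spins, so that $\E Y=\pi_U(M)$. Let $I$ be the number of isolated sites in $W$. Given the bonds, $M=Y+Z$, where $Z$ is symmetric and is the sum of $I$ independent fair signs and an independent remainder. No value of $Z$ has probability above $(1+I)^{-1/2}$. The conditional mean of $\sgn M$ is therefore
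\[
\PP(-Y<Z\le Y)\le2Y(1+I)^{-1/2}.
\]
Now condition only on the cluster of the frozen spins. If $Y>N/2$, we simply use $\sgn M\le2Y/\sqrt N$. If $Y\le N/2$, then $W$ contains at least $N/(2q+2)$ mutually nonadjacent sites outside this cluster. The remaining bonds are dominated by independent percolation of density $1-e^{-2\beta}$. Hence $I$ dominates a binomial variable with at least $N/(2q+2)$ trials and success probability $e^{-2\beta q}$. The conditional mean of $(1+I)^{-1/2}$ is then at most $C/\sqrt N$. This proves (\ref{anti}).

Let $U$ be the set of sites of $\Lambda$ within distance $R=\lfloor\lambda t/\log q\rfloor$ of $W$. Then $|U|\le Nq^{R+1}$, and $\pi_U(M)\le Nu_R$ by the Griffiths inequality. Lemma~\ref{lem:compare}(a) and (\ref{anti}) give $Q(t)\le C\sqrt N(u_R+e^{-\lambda t/2})$. We conclude as in Theorem~\ref{thm:m}.

\emph{Proof of (\ref{Qlow}).} Put $r=\lceil2e^2qt+2\log N\rceil$. Then $r\le C(t+L)$ and $2N\zeta_r(t)\le2/N$. For $x\in W$ we have $B_{L+r}\subset B_{2L+r}(x)$. In the plus state of $B_{L+r}$, the mean of $M$ is thus at least $Nu_{2L+r}$. Its variance is at most $\kappa N$, by GHS and (\ref{S1}). Chebyshev's inequality and Lemma~\ref{lem:compare}(b) give
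\[
Q(t)\ge1-\frac{2\kappa}{Nu_{2L+r}^2}-\frac2N\ge1-\frac{2\kappa+2}{Nu_{2L+r}^2}.
\]
It remains to insert (\ref{S2}).

\emph{Proof of (\ref{Qfin}).} The upper bound is Lemma~\ref{lem:compare}(a) with $U=\Lambda$, since $\pi_\Lambda(\sgn M)=0$. For the lower bound, couple the evolutions started from all plus and all minus. By symmetry, $\E s_x(t)$ is the probability that they differ at $x$. This is at least the probability $e^{-2t}$ that no clock has rung at $x$.

Next, $s_x(t)$ agrees with the spin at $x$ in the free evolution in $\Lambda\cap B_r(x)$, except with probability $\zeta_r(t)$. These local evolutions are independent for $d(x,y)>2r$, in which case the covariance of $s_x(t)$ and $s_y(t)$ is at most $8\zeta_r(t)$. Thus
\[
{\rm Var}\,M(t)\le CN\sum_{r\ge0}q^{2r}\zeta_r(t)=CNe^{2q^3t}.
\]
Since $\E M(t)\ge Ne^{-2t}$, Chebyshev's inequality completes the proof.
\end{proof}

\subsection{$\bar z$ and $\mu$ for entire lattices and bulk lattices}

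We now take the arrangement of Ref.~\cite{SS}. The spins evolve in $\Lambda=\Lambda_{L_{\rm out}}$ and are summed over $W=\Lambda_{L_{\rm in}}$, with $L_{\rm out}=L_{\rm in}+\delta L$.

\begin{theorem}\label{thm:tau}
For every hyperbolic tiling $\{p,q\}$, all sufficiently large $L_{\rm in}$, and all $0\le\delta L\le\infty$,
\begin{equation}
\tau\asymp
\begin{cases}
\min\{\epsilon^{-1}\log(1+\epsilon N),\,L_{\rm out}\}, & 0<\epsilon\le\epsilon_0,\\[1mm]
\min\{N,\,L_{\rm out}\}, & -c/N\le\epsilon\le0,\\[1mm]
L_{\rm out}, & -\epsilon_0\le\epsilon\le-C/N .
\end{cases}
\label{tau}
\end{equation}
In the last case, $\tau=\infty$ when $\delta L=\infty$.
\end{theorem}

\begin{proof}
Let $\tau_*$ be $\epsilon^{-1}\log(1+\epsilon N)$, $N$ and $\infty$ in the three cases. For $\epsilon>0$ and a fixed $b>0$, the equation $N\cM(t,\epsilon)^2=b$ has the solution $t=(2\epsilon)^{-1}\log(1+\epsilon N/b)$, which is of order $\tau_*$. For $\epsilon\le0$ we have $N\cM^2\asymp N/t+N|\epsilon|$. Hence (\ref{Qup}) gives $\tau\le C\tau_*$. Equations (\ref{Qfin}) and (\ref{layers}) give $\tau\le CL_{\rm out}$.

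Put $L=pL_{\rm in}$. By (\ref{Qlow}) and (\ref{layers}), $Q(t)>1/2$ whenever $t+L\le c\min(\tau_*,L_{\rm out})$. Therefore $\tau+L\ge c\min(\tau_*,L_{\rm out})$. For large $N$, (\ref{Qfin}) also gives $\tau\ge c\log N\ge cL$. The two lower bounds together prove (\ref{tau}).
\end{proof}

In the bulk limit $\delta L=\infty$, the critical relaxation time is of order $N$, and the critical window has width of order $1/N$. Thus
\begin{equation}
\bar z=1,\qquad\mu=1 .
\end{equation}
The scaling variables can also be read directly from Theorem~\ref{thm:Q}, because $\sqrt N\cM(t,\epsilon)=\cM(t/N,\epsilon N)$. For $t=xN$ and $\epsilon=y/N$, with $x>0$ and $y$ fixed, we obtain
\begin{equation}
1-\frac{C}{\cM(Cx,y)^2}\le\liminf_{N\to\infty}Q\le\limsup_{N\to\infty}Q\le C\cM(cx,y).
\end{equation}

For finite $\delta L$ the outcome at $T_c$ is different. If $\delta L$ is fixed, as for an entire lattice with $\delta L=0$, then $\tau$ grows as $\log N$ and $\bar z=0$. If $\delta L\asymp N^b$ with $b>0$, then $\bar z=\min(b,1)$. The limits $N\to\infty$ and $\delta L\to\infty$ therefore do not commute.

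\section{Results: static estimates}
\label{sec:static}

\subsection{The two-point function}

We begin with (\ref{S1}). Only this subsection uses (G1)--(G3). The upper bound in part (i) adapts an argument of Gou\"ezel for random walks \cite{Gouezel}. Part (ii) is the Ising counterpart of Hutchcroft's theorem \cite{HutHyp}. It uses his idea that a distant half-space carries a small share of the correlations.

\begin{proposition}\label{prop:G}
(i) There is a constant $A$ such that $ce^{-C\epsilon n}\le a_n\le A$ for $0\le\epsilon\le\epsilon_0$ and all $n$.

(ii) For $|\epsilon|\le\epsilon_0$ we have $\|G\|\le\kappa$. Moreover, the kernel $G(x,y)\one[d(x,y)>r]$ has norm at most $Ce^{-cr}$.
\end{proposition}

\begin{proof}[Proof of (i)]
For any $\xi,\eta\in\bar V$, some $g\in\Gamma$ has $g\eta\ne\xi$. By compactness, there is a finite set $\Gamma_0\subset\Gamma$ such that for every pair, some $g_1\in\Gamma_0$ has $\rho(\xi,g_1\eta)\ge c$. Given sites $x=g_0o$ and $y$, apply this to $(g_0^{-1}o,y)$ and put $g=g_0g_1$. Since $(g_0^{-1}o\,|\,g_1y)\le C$, there is a fixed integer $D$ such that
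\[
d(x,go)\le D,\qquad\bigl|\,|gy|-|x|-|y|\,\bigr|\le D .
\]
For $z=gy$, the Griffiths inequality gives $G(o,z)\ge(\tanh\beta)^DG(o,x)G(o,y)$.

The map $(x,y)\mapsto z$ on $S_n\times S_k$ has bounded multiplicity. Indeed, $(x|z)\ge n-D$, so by (G1) any two possible sites $x$ are within distance $2D+2\delta_0$. For each $x$ there are boundedly many $g$ with $d(x,go)\le D$, and $g$ determines $y$.

The Griffiths inequality also gives $a_{j+1}\le qa_j/\tanh\beta$. Summing over $x$ and $y$, we find $a_na_k\le C_1a_{n+k-D}$ for $n,k\ge D$, with a constant $C_1\ge1$. Thus $b_j=a_{j+D}/C_1$ satisfies $b_jb_k\le b_{j+k}$. For $\epsilon>0$ this sequence is bounded by $\chi<\infty$, which forces $b_j\le1$. This proves $a_n\le A$.

Summing the Simon--Lieb inequality over the sites outside $B_n$ gives $\chi\le A(n+1)+a_n\chi$. By (\ref{chilow}), $a_n\ge1-Aq\epsilon(n+1)$. For small $\epsilon$ it follows that $a_n\ge1/2$ for $n\le j_0+D$, where $j_0=\lfloor c/\epsilon\rfloor\ge1$. Hence $b_j\ge(2C_1)^{-1-j/j_0}$ for all $j$, which is the lower bound. Both bounds extend to $\epsilon=0$, because $G$ is continuous from the left in $\beta$.
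\end{proof}

\begin{proof}[Proof of (ii)]
We first work at $\beta_c$. Consider the measures on $\bar V$
\[
\sigma_R=\frac1R\sum_{1\le|y|\le R}G(o,y)\,\delta_y ,
\]
whose mass is at most $A$.

\emph{Step 1. A subsequential weak limit $\sigma$ of $\sigma_R$, as $R\to\infty$, has no atoms.} It has none in $V$, since sites are isolated points. For $g\in\Gamma$ we have $G(o,gy)\ge G(o,go)G(o,y)$ and $|gy|\le|y|+|go|$. Hence $G(o,go)\,g_*\sigma_R$ is at most $\sigma_R$ plus a measure of mass $A(|go|+1)/R$. In the limit,
\begin{equation}
\sigma\{g\xi\}\ge G(o,go)\,\sigma\{\xi\}.
\label{atom}
\end{equation}

Fix $\xi\in\partial V$. By (G3) there is an open set $\Omega\subset\bar V$ meeting $\partial V$ such that only a finite number $k$ of elements $g\in\Gamma_\xi$ have $g\Omega\cap\Omega\ne\emptyset$. By (G2), transitivity and compactness, finitely many translates of $\Omega$ cover $\bar V$. The sum of $G(o,\cdot)$ over the sites of $g\Omega$ is at most $1/G(o,go)$ times its sum over those of $\Omega$. Since $\chi=\infty$, the latter sum is infinite.

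Let $\Gamma'=\{g:g^{-1}o\in\Omega\}$. As $G(o,go)=G(o,g^{-1}o)$, we have $\sum_{g\in\Gamma'}G(o,go)=\infty$. If $g,g'\in\Gamma'$ and $g\xi=g'\xi$, then $g'^{-1}g\in\Gamma_\xi$ maps $g^{-1}o\in\Omega$ to $g'^{-1}o\in\Omega$. Thus $g\mapsto g\xi$ is at most $k$-to-one on $\Gamma'$. Summing (\ref{atom}) gives $\sigma\{\xi\}\sum_{g\in\Gamma'}G(o,go)\le kA$, so that $\sigma\{\xi\}=0$.

\emph{Step 2. Put $O_x=\{y:d(x,y)\le|x|\}$. Then $\eta_R=\sup_x\sigma_R(O_x)$ tends to zero.} For $y\in O_x$ we have $(x|y)\ge|y|/2$. Hence $O_x\setminus B_r$ lies within $\rho$-distance $Ce^{-ar/2}$ of $x$, while $\sigma_R(B_r)\le Ar/R$. Suppose that $\sigma_{R_j}(O_{x_j})\ge\eta>0$ with $R_j\to\infty$. Along a subsequence, $x_j\to\xi\in\bar V$ and $\sigma_{R_j}\to\sigma$. Every closed $\rho$-ball of positive radius about $\xi$ then has $\sigma$-mass at least $\eta$. This contradicts Step 1.

\emph{Step 3. A kernel of small norm.} Let
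\[
K(x,y)=R^{-1}G(x,y)\one[1\le d(x,y)\le R],\qquad K'(x,y)=K(x,y)\one[\,|y|\le|x|\,].
\]
The column sums of $K'$ are at most $A$. Its row sums are at most $\eta_R$, because an element $g$ with $gx=o$ maps $\{y:|y|\le|x|\}$ onto $O_{go}$. The Schur test gives $\|K'\|\le\sqrt{A\eta_R}$. Since $K\le K'+K'^{\,\rm T}$ entry by entry, we can fix $R$ so that $\|K\|\le1/2$.

\emph{Step 4. Iteration.} For general $\beta$, define $K_\beta(x,y)=R^{-1}G_{B_n(x)}(x,y)$ when $n=d(x,y)\in[1,R]$, and $K_\beta(x,y)=0$ otherwise. Then $K_{\beta_c}\le K$. The kernel $K_\beta$ is invariant under $\Gamma$, has finite range and involves only finite systems, so its norm is continuous in $\beta$. We may thus assume that $\|K_\beta\|\le2/3$ for $|\epsilon|\le\epsilon_0$.

Average the Simon--Lieb inequality over the spheres $S_1(x),\dots,S_R(x)$. With $E(x,y)=\one[d(x,y)\le R]$, this gives $G_\Lambda\le E+K_\beta G_\Lambda$ entry by entry, for every finite $\Lambda$. Iterating and then letting $\Lambda\uparrow V$, we obtain
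\[
G\le\sum_{j\ge0}K_\beta^{\,j}E .
\]
The $j$th term has norm at most $(2/3)^j|B_R|$ and range at most $(j+1)R$. Both assertions follow.
\end{proof}

\subsection{Susceptibility and critical isotherm}

Let $\meq(h)=\lim_{\Lambda\uparrow V}\av{s_o}_{\Lambda,h}$, with free boundary and a uniform field $h\ge0$.

\begin{proposition}\label{prop:eos}
For $0<\epsilon\le\epsilon_0$ we have $\chi\le C/\epsilon$. For $|\epsilon|\le\epsilon_0$ we have $\meq(h)\le C(h^{1/3}+\epsilon_-^{1/2})$.
\end{proposition}

Bounds of this kind are known consequences of the bubble condition $\sum_xG(o,x)^2<\infty$ \cite{AG,AF,Schonmann}, which Proposition~\ref{prop:G} supplies. We give a direct proof for our lattices. It takes two ideas from Aizenman and Fern\'andez \cite{AF} (see also \cite{Panis}): the bound on the truncated correlation by paths that avoid the field, and the extrapolation to $\epsilon<0$.

\begin{proof}
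Fix $\ell=\lceil8\kappa^2\rceil$. For a bond $e=xy$ put $s_e=s_xs_y$ and $\Delta(e)=\av{s_e}_h-\av{s_e}_0\ge0$. Consider a finite system with $\|G\|\le\kappa$ and with all magnetizations $m_x$ at most $m$. Lemma~\ref{lem:energy} of the Appendix states that
\begin{equation}
\sum_{e\in P}\Delta(e)\ge c\Bigl[\Bigl(\sum_{x\in P}m_x\Bigr)^2-\kappa^2\ell m^2\Bigr]
\label{energy}
\end{equation}
for every self-avoiding path $P$ of $\ell$ sites whose couplings lie in $[\beta_c/4,\beta_c]$.

\emph{Susceptibility.} Let $\epsilon>0$, and put $\mathcal D(e)=\sum_{x,y}\av{s_xs_y;s_e}$ at zero field. Take $m=\chi h$ in (\ref{energy}), divide by $h^2$, and let $h\to0$ and then $\Lambda\uparrow V$. The Lebowitz inequality and $\chi<\infty$ justify the last limit by dominated convergence. We obtain $\sum_{e\in P}\mathcal D(e)\ge c\chi^2$. The same domination shows that $\chi$ is locally absolutely continuous, with
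\[
\frac{d\chi}{d\beta}=\sum_e\sum_y\av{s_os_y;s_e}=\frac12\sum_{e\ni o}\mathcal D(e).
\]
Here we used $\sum_vF(o,v)=\sum_vF(v,o)$ for a $\Gamma$-invariant $F\ge0$, which follows from the substitution $g\mapsto g^{-1}$. Every bond is the image of a bond at $o$, so $d\chi/d\beta\ge c\chi^2$. Integration up to $\beta_c$ gives $1/\chi\ge c\epsilon$.

\emph{Magnetization for $\epsilon\ge0$.} Let $\epsilon>0$ and $h>0$, and put $m=\meq(h)$. We claim that
\begin{equation}
\limsup_{\Lambda\uparrow V}\av{s_o;s_x}_{\Lambda,h}\le C\,G(o,x)\,e^{-cm^2|x|}.
\label{mass}
\end{equation}
Fix $x$ with $n=|x|\ge1$. Take $\Lambda$ so large that $m_y\ge3m/4$ throughout $B_n$.

Represent the field by bonds to an extra ``ghost'' site $\gh$. Let $\mathcal Z_h(J)$ be the high-temperature sum over even subgraphs, with weight $\tanh J_e$ for a lattice bond and $\tanh h$ for a ghost bond. Let $\mathcal K$ run over the connected sets of lattice bonds in $\Lambda$ whose sites of odd degree are exactly $o$ and $x$. Obtain $J^{\mathcal K}$ from $J\equiv\beta$ by removing all lattice bonds that touch a site of $\mathcal K$. Then
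\begin{equation}
\av{s_o;s_x}_{\Lambda,h}\le\sum_{\mathcal K}(\tanh\beta)^{|\mathcal K|}\frac{\mathcal Z_h(J^{\mathcal K})}{\mathcal Z_h(J)},
\label{paths}
\end{equation}
with equality at $h=0$; this is derived in the Appendix. Put
\[
\Phi(J)=\log\av{e^{h\sum_ys_y}}_{J,0}=\log\frac{\mathcal Z_h(J)}{\mathcal Z_0(J)}+|\Lambda|\log\cosh h,
\]
so that $\partial\Phi/\partial J_e=\Delta(e)\ge0$. Each term of (\ref{paths}) equals its zero-field value times $e^{\Phi(J^{\mathcal K})-\Phi(J)}$. It therefore suffices to prove that
\begin{equation}
\Phi(J)-\Phi(J^{\mathcal K})\ge cm^2k,\qquad k=\lfloor n/\ell\rfloor .
\label{cost}
\end{equation}

The set $\mathcal K$ contains a self-avoiding path from $o$ to $x$. Its initial part contains $k$ disjoint paths $P_1,\dots,P_k\subset B_n$ of $\ell$ sites each. Let $P_*$ be the set of their sites. Lower the couplings of these paths to $\beta-r$, where $0\le r\le r_0=\min(\beta_c/4,1/(8\kappa))$. Each site belongs to at most two of the weakened bonds. Thus (\ref{ghs}) gives
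\[
-\frac d{dr}\sum_{y\in P_*}m_y\le2m\sum_{y,z\in P_*}G(y,z)\le2m\kappa|P_*| .
\]
The average of $m_y$ over $P_*$ therefore remains at least $m/2$. By (\ref{energy}) and the Cauchy--Schwarz inequality,
\[
-\frac{d\Phi}{dr}\ge ck\bigl(\ell^2m^2/4-\kappa^2\ell m^2\bigr)\ge ck\ell^2m^2/8 .
\]
We integrate up to $r_0$. Lowering the couplings further to $J^{\mathcal K}$ can only decrease $\Phi$. This proves (\ref{cost}), and hence (\ref{mass}).

Now sum (\ref{mass}) over $x$, using $a_n\le A$. The finite-volume terms are dominated by the summable function $G(o,x)$. Fatou's lemma gives
\[
\meq(h_2)-\meq(h_1)\le C\int_{h_1}^{h_2}\meq(h)^{-2}\,dh\qquad(0<h_1<h_2).
\]
The function $\meq$ is Lipschitz with constant $\chi$ and vanishes at $0$. Hence $\meq(h)^3\le Ch$, uniformly in $\epsilon>0$. Left continuity in $\beta$ extends the bound to $\epsilon=0$.

\emph{Magnetization for $\epsilon<0$.} Fix a finite $\Lambda$, and let $m_0=\max_xm_x$ at $(\beta,h)$. Move along the line $(\beta-r,\,h+qm_0r)$. By (\ref{ghs}),
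\[
\frac{dm_x}{dr}\ge q\bigl(m_0-\max_ym_y\bigr)\frac{\partial m_x}{\partial h}.
\]
Every $m_x$ is thus nondecreasing while the maximum is below $m_0$, so the maximum never falls below $m_0$. At $r=\epsilon_-$ the critical bound gives $m_0^3\le C(h+qm_0\epsilon_-)$. This implies the assertion.
\end{proof}

\subsection{Magnetization induced by a distant boundary}

\begin{proposition}
The estimate (\ref{S2}) holds for $|\epsilon|\le\epsilon_0$ and $R\ge1$. In particular, $u_R\asymp R^{-1/2}$ at $T_c$.
\end{proposition}

This extends the result for trees \cite{HK}. For the upper bound we follow the strategy used on $\mathbb Z^d$ by van Engelenburg, Garban, Panis and Severo \cite{vEGPS}, who bound $u_R$ by a renormalization argument that compares the boundary with a uniform field.

\begin{proof}
\emph{Upper bound.} Let $F_n(f)=\av{s_o}_{B_n,f}$, with free boundary and field $f$. Let $S_n'$ be the set of sites of $S_n$ with a neighbor in $S_{n+1}$. For $0<h\le1$, put $b=(q+1)h$ and
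\[
\varphi_n=\sum_{y\in S_n'}\av{s_o;s_y}_{B_n,b}.
\]
We first show that
\begin{equation}
u_{2R}\le\meq(b)+\beta q\,\varphi_n\,u_R\qquad(0\le n<R).
\label{renorm}
\end{equation}
Couple the plus and minus states of $B_{2R}$ so that $s^+\ge s^-$. Let $f^\pm$ be the fields exerted on $B_n$ by the spins $s^\pm$ of $S_{n+1}$, and put $k=(f^+-f^-)/2\ge0$. The Markov property and (\ref{dss}) give
\[
2u_{2R}=\E[F_n(f^+)-F_n(f^-)]\le2\,\E F_n(k).
\]
By the Griffiths and GHS inequalities,
\[
F_n(k)\le F_n(b+k)\le F_n(b)+\sum_{y\in S_n'}k_y\av{s_o;s_y}_{B_n,b}.
\]
Since $B_R(z)\subset B_{2R}$ for $z\in S_{n+1}$, we have $\E k_y\le\beta qu_R$. This proves (\ref{renorm}).

We next find an $n$ for which $\varphi_n$ is small. Consider $B_{n+1}$ in the field $h$. Let each site of $S_{n+1}$ keep one uniformly chosen bond to $S_n$, and delete its other bonds. This lowers $\av{s_o}$. Summing over the spins of $S_{n+1}$ then produces an additional field $k'$ on $S_n'$. Each kept bond contributes ${\rm artanh}(\tanh\beta\tanh h)\in[ch,h]$, so that $k'_y\le qh$ and $\E k'_y\ge ch$. By GHS,
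\[
F_{n+1}(h)-F_n(h)\ge\E[F_n(h+k')-F_n(h)]\ge ch\,\varphi_n .
\]
The left sides sum to at most $\meq(h)$. Hence some $n<R$ has $\varphi_n\le C\meq(h)/(hR)$.

Choose $h=(\theta/R+\epsilon_-)^{3/2}$. Proposition~\ref{prop:eos} gives $\varphi_n\le C/\theta$. For a sufficiently large constant $\theta$, (\ref{renorm}) becomes
\[
u_{2R}\le C(R^{-1}+\epsilon_-)^{1/2}+\tfrac12u_R .
\]
If our choice has $h>1$, this inequality holds trivially for large $C$. Since $\sqrt2/2<1$, induction over powers of two and the monotonicity of $u_R$ give
\[
u_R\le C(R^{-1}+\epsilon_-)^{1/2}.
\]

For $\epsilon>0$, some $n$ with $1\le n\le\lceil2\chi\rceil\le C/\epsilon$ has $a_n\le1/2$. Merge the frozen spins into one site and apply the Simon--Lieb inequality. This gives $u_R\le u_{R-n}/2$ for $R\ge n$. After $\lfloor R/(2n)\rfloor$ iterations we obtain $u_R\le CR^{-1/2}e^{-c\epsilon R}$. In view of (\ref{landau}), the upper bound is proved.

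\emph{Lower bound.} Let $\epsilon\ge0$. Put $f(x)=R^{-1}\one[R<|x|\le2R]$ and $\psi=Gf$. By Proposition~\ref{prop:G}(i),
\[
\psi(o)\ge ce^{-C\epsilon R},\qquad \psi(v)\le A(|v|+2R+1)/R .
\]
By Proposition~\ref{prop:G}(ii), the restriction of $\psi$ to $|v|>\theta R$ has $\ell^2$ norm at most $Ce^{-c(\theta-2)R}q^{R+1}$. This is bounded if the constant $\theta$ is large. Treating $|v|\le\theta R$ and $|v|>\theta R$ separately, we obtain
\[
\sum_vG(o,v)\psi(v)^3\le C_2R .
\]
Apply the field $bf$, with $b\ge0$, to a finite $\Lambda\supset B_{2R}$. Then $m_v\le b\psi(v)$, and Lemma~\ref{lem:deplete} of the Appendix gives
\[
\frac{dm_o}{db}=\sum_xf(x)\av{s_o;s_x}\ge(G_\Lambda f)(o)-C_2Rb^2 .
\]
The field vanishes in $B_R$, so $m_o\le u_R$. Integrating and letting $\Lambda\uparrow V$, we find $u_R\ge b\psi(o)-C_2Rb^3/3$. The choice $b^2=\psi(o)/(C_2R)$ yields $u_R\ge cR^{-1/2}e^{-C\epsilon R}$.

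For $\epsilon<0$, $u_R$ is at least its value at $\beta_c$, and it is also at least $u_\infty\ge c|\epsilon|^{1/2}$. By (\ref{landau}), this completes the proof.
\end{proof}

\section{Discussion}

Theorem~\ref{thm:m} confirms the view of Ref.~\cite{SS} that critical dynamics on a negatively curved surface is of mean-field type. The product $\bar z\mu$, which governs the divergence $\epsilon^{-\bar z\mu}$ of the relaxation time of the infinite lattice, equals $1$ as predicted there.

The separate values of $\bar z$ and $\mu$ depend in addition on the size of the fluctuations. The sign of $M$ is lost when its mean, of order $Nt^{-1/2}$, falls to its standard deviation. On the complete graph the critical standard deviation is of order $N^{3/4}$, which leads to the known time scale $N^{1/2}$ \cite{LLP}. For $N$ sites of a hyperbolic lattice, (\ref{S1}) shows that it is only of order $N^{1/2}$, even though $\chi$ is infinite. The time scale is then $N$. On closed hyperbolic surfaces, where static data have been analyzed with $\mu=2$ \cite{BPR}, the value $\bar z=1/2$ remains plausible. We have not treated that geometry.

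Equation (\ref{tau}) shows why the bulk exponent is hard to reach by discarding outer layers. At $T_c$ one needs $\delta L$ of order $N$, and hence a lattice whose size is exponential in $N$. We also note that the estimate $\bar z=0.90(2)$ was obtained at $T=1.25$, whereas the series for the infinite $\{7,3\}$ lattice gives $\tanh\beta_c=0.51\pm0.04$, or $T_c\approx1.8$ \cite{BPR}. Our theorems concern a neighborhood of the bulk $T_c$. They make no statement about the scaling of open lattices observed at lower temperatures \cite{SS,Dey}.

Our bounds determine the exponents and exclude logarithmic corrections to $m(t)\asymp t^{-1/2}$ and $\tau\asymp N$. They do not determine amplitudes, nor do they show that $Q$ converges to a single scaling function. Below $T_c$ they give the order of $m(t)$, but not the rate at which it approaches the spontaneous magnetization.

\section{Conclusion}

We have proved that, on every regular hyperbolic tiling, the Ising magnetization near $T_c$ relaxes as the solution of the Landau equation, up to constant changes of scale. The bulk exponents of the short-time relaxation method are $\bar z=1$ and $\mu=1$. With finitely many outer layers, the critical relaxation time is of order $\min(N,L_{\rm out})$. These results rest on the boundedness of the critical two-point function on $\ell^2$, which makes the relaxation problem equivalent to a static one.

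\appendix
\section{Correlation estimates in a field}

Here the graph is finite, the couplings and fields are arbitrary and nonnegative, and $G$ is the zero-field correlation of this graph.

We use random currents on the graph with the ghost site $\gh$ \cite{Aiz}. A current $\mathbf n$ has weight $\prod_eJ_e^{\mathbf n_e}/\mathbf n_e!$, and its sources are the sites of odd total current. Let $\PP^{A}$ be the normalized law with source set $A$, and let $\PP^{A,B}=\PP^A\otimes\PP^B$. Connections refer to the sum of the two currents. The switching lemma states that, in the unnormalized sum and on the event that $x$ and $y$ are connected, both source sets may be changed by the symmetric difference with $\{x,y\}$. If one current lives on a subgraph, the connection must lie in that subgraph \cite[Lemma 2.2]{ADS}. It gives
\begin{gather}
\av{s_x;s_y}=\av{s_xs_y}\,\PP^{xy,\emptyset}(x\not\leftrightarrow\gh),\label{sw1}\\
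\PP^{\emptyset,\emptyset}(v\leftrightarrow\gh)=m_v^2,\label{sw2}\\
G(x,y)\,\PP^{xy,\emptyset}(x\leftrightarrow v)=G(x,v)G(v,y)\qquad(h=0).\label{sw3}
\end{gather}

To obtain (\ref{paths}), keep in (\ref{sw1}) only the condition that the odd bonds of the first current do not join $o$ to $\gh$. These bonds form a high-temperature graph with odd sites $o$ and $x$. Its component containing $o$ is one of the sets $\mathcal K$. The remainder is an arbitrary even subgraph avoiding the sites of $\mathcal K$, and these subgraphs have total weight $\mathcal Z_h(J^{\mathcal K})$. At $h=0$ no condition has been dropped, so that equality holds.

The first lemma combines standard manipulations from Refs.~\cite{Aiz,AF}.

\begin{lemma}\label{lem:deplete}
For all sites $x$ and $y$,
\[
\av{s_x;s_y}\ge G(x,y)-\sum_vG(x,v)\,m_v^2\,G(v,y).
\]
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the set of sites connected to $\gh$. Fix $\mathcal C$ in (\ref{sw1}) and sum over the currents in its complement, where the ghost bonds carry no current. This gives
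\[
\av{s_x;s_y}=\E^{\emptyset,\emptyset}\bigl[G_{\mathcal C^c}(x,y)\bigr].
\]
By (\ref{sw2}), it suffices to prove for every set $S$ that
\[
G(x,y)-G_{S^c}(x,y)\le\sum_{v\in S}G(x,v)G(v,y).
\]
This is clear if $x$ or $y$ lies in $S$. Otherwise, take a zero-field current with sources $x,y$ on the whole graph and a sourceless current on $S^c$. By the switching lemma, the left side is $G(x,y)$ times the probability that their sum fails to connect $x$ to $y$ within $S^c$. On that event the first current connects $x$ to some $v\in S$. A union bound and (\ref{sw3}) complete the proof.
\end{proof}

\begin{lemma}\label{lem:energy}
Suppose that $\|G\|\le\kappa$ and that $m_v\le m$ for all $v$. Let $P$ be a self-avoiding path of $\ell\ge2$ sites with couplings in $[\beta_c/4,\beta_c]$. Then (\ref{energy}) holds with a constant $c>0$ that depends only on $\ell$ and $\beta_c$.
\end{lemma}

\begin{proof}
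Put $\Delta(x,y)=\av{s_xs_y}_h-G(x,y)$. Lemma~\ref{lem:deplete} gives
\begin{equation}
\sum_{x,y\in P}\Delta(x,y)\ge\Bigl(\sum_{x\in P}m_x\Bigr)^2-m^2\|G\one_P\|_2^2
\ge\Bigl(\sum_{x\in P}m_x\Bigr)^2-\kappa^2\ell m^2 .
\label{pairs}
\end{equation}
It remains to bound the left side by a multiple of $\sum_{e\in P}\Delta(e)$.

Couple the FK measures with and without the ghost bonds so that the first dominates the second \cite{Grimmett}. The open bonds outside $P$ induce partitions $\alpha$ and $\alpha'$ of the sites of $P$, with $\alpha$ coarser than or equal to $\alpha'$. In either measure, the conditional law of the bonds of $P$ is the FK measure on $P$ with the induced partition as boundary condition. Denote it by $\phi^\alpha$, and let $f_{xy}(\alpha)$ be its probability of connecting $x$ and $y$, the identifications in $\alpha$ included. Then
\[
\Delta(x,y)=\E[f_{xy}(\alpha)-f_{xy}(\alpha')]\le\PP(\alpha\ne\alpha').
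\]

Suppose that $\alpha$ is strictly coarser than $\alpha'$. Then $\phi^\alpha$ dominates $\phi^{\alpha'}$. The two measures differ, because the ratio of the probabilities of the all-closed and all-open configurations is $2^{|\alpha|-1}/\prod_{e\in P}(e^{2J_e}-1)$, where $|\alpha|$ is the number of blocks. Some bond is therefore strictly more likely to be open under $\phi^\alpha$. Since
\[
\phi^\alpha(e\text{ open})=\tfrac12(1-e^{-2J_e})\,[1+f_e(\alpha)],
\]
it follows that $\sum_{e\in P}[f_e(\alpha)-f_e(\alpha')]>0$. There are finitely many pairs of partitions, and the couplings of $P$ range over a compact set. This sum is thus at least a constant $c_\ell>0$. Taking expectations, we obtain
\[
\sum_{e\in P}\Delta(e)\ge c_\ell\,\PP(\alpha\ne\alpha')\ge\frac{c_\ell}{\ell^2}\sum_{x,y\in P}\Delta(x,y).
\]
Together with (\ref{pairs}), this proves the lemma.
\end{proof}

\end{document}
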